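\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\Sep}{\mathit{Sep}}

\begin{document}

\title[Automorphism Groups of Full Shifts]{First Order Theories of Automorphism Groups of Full Shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Full shift, automorphism group, open set, periodic orbit, first order theory, definability, interpretation.}

\begin{abstract}
We show that the automorphism groups of the full shifts on $m$ and on $n$ letters have the same first order theory only if $m=n$. In particular, the automorphism groups of the $2$-shift and the $3$-shift are not isomorphic, which answers a question of Boyle, Lind and Rudolph. We also show that the actions of these groups on periodic orbits of large length are definable by a single formula with parameters.
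\end{abstract}

\maketitle

\section{Introduction}\label{in}

The group $G_n$ of automorphisms of the two-sided full shift on $n\geq2$ letters, that is, the group of reversible one-dimensional cellular automata, has been studied since the work of Hedlund \cite{he69}. It is countable and residually finite, and it contains every finite group \cite{he69,blr88}. Its dependence on $n$ is hard to detect, because any two of these groups embed in each other \cite{kr90}. By Ryan's theorem \cite{ry72} the center of $G_n$ is generated by the shift, so roots of the shift distinguish some pairs, such as $G_2$ and $G_4$. Boyle, Lind and Rudolph \cite{blr88} asked whether $G_2$ and $G_3$ are isomorphic, and the question was repeated in \cite{bo08}. To our knowledge it has remained open.

The closest results we know concern the stabilized groups, which consist of the homeomorphisms commuting with some power of the shift. Hartman, Kra and Schmieding \cite{hks22} distinguished many of these larger groups, and Schmieding \cite{sc22} proved that two of them are isomorphic exactly when the alphabet sizes have a common power. These theorems do not decide the question for $G_n$. As for normal subgroups of $G_n$, Frisch, Schlank and Tamuz \cite{fst19} showed that the amenable ones are central.

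Our approach has a parallel in the first order study of lattices of open sets. Grzegorczyk \cite{gr51} recognized the cofinite sets in such a lattice and counted their missing points by means of connected components. Kudinov and Selivanov \cite{ks17} carried this out in the countable lattice of effectively open subsets of $\mathbb{R}^n$. Their key step defines the finite sets by a separation property, in which an existential quantifier supplies a small enough neighborhood. For groups of homeomorphisms having elements of arbitrarily small support, access to open sets is provided by Rubin's theory \cite{ru96,bem}, and Koberda and de la Nuez Gonz\'alez \cite{kn} combine it with counting of components. This theory does not apply to $G_n$: the support of a non-trivial automorphism is open and shift-invariant, hence dense.

In this paper we adapt the counting method of \cite{gr51,ks17} to $G_n$. In Section \ref{normal} we attach open sets to every normal subgroup and show that they are cofinite when the subgroup is not central. We then prove a separation lemma, and deduce that every symmetric quotient by such a subgroup in which a certain fixed element survives has as its degree the number of periodic orbits of some length. In Section \ref{fo} we turn the separation lemma into a first order definition of the actions on periodic orbits. Counting these orbits gives, for $n<m$, a sentence true in $G_n$ and false in $G_m$. Some remaining questions are collected in Section \ref{con}.

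The final counting step is taken from \cite{gr51,ks17}, and the use of commutation to express disjointness goes back to Rubin. The dynamical tools are the marker automorphisms of \cite{he69,blr88}, used with several tracks as in Salo's work \cite{sa22}, and Krieger's marker lemma.

\section{Preliminaries}\label{prel}

Fix $n\geq2$. Let $X=\{0,\ldots,n-1\}^{\Z}$, let $(\sigma x)_i=x_{i+1}$, and let $G=G_n$ be the group of homeomorphisms of $X$ commuting with $\sigma$. We write $x[i,j]$ and $x[i,j)$ for subwords of $x$. A {\em subshift} is a closed set $Z$ with $\sigma Z=Z$, and its {\em words} are the subwords of its points. Every $g\in G$ has a {\em radius}, by which we mean a number $\rho$ such that $(gx)_0$ and $(g^{-1}x)_0$ depend only on $x[-\rho,\rho]$.

The {\em period} of a point always means its least period. Let $O_k$ be the set of $\sigma$-orbits of length $k$, let $N_k(n)=|O_k|$, and let $\psi_k:G\to\Sym(O_k)$ be the natural action. Since $kN_k(n)$ is the number of primitive words of length $k$, we have $kN_k(n)\leq n^k$ and $kN_k(n)/n^k\to1$.

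We use two known facts. The first is from \cite{bk87} (see also \cite[Section 7]{blr88}). The second is the usual consequence of Krieger's marker lemma \cite[Lemma 10.1.8]{lm95}.

\begin{lem}\label{known}
\begin{enumerate}
\item The homomorphism $\psi_k$ is surjective for every $k$.
\item For every subshift $Z$ and $b\geq1$ there is a clopen $B\subseteq Z$ such that the sets $\sigma^iB$, $0\leq i<b$, are pairwise disjoint, and every point of $Z$ whose orbit misses $B$ is periodic of period less than $b$.
\end{enumerate}
\end{lem}

The next lemma is a variant of a result in \cite{bk87}.

\begin{lem}\label{moves}
If $g\in G$ is not a power of $\sigma$, then $\psi_k(g)\neq1$ for all large $k$.
\end{lem}

\begin{proof}
Let $\rho$ be a radius of $g$. Take a word $w$ that begins and ends with $1$ and contains all words of length $2\rho+1$. For $k>2|w|+2\rho$, let $x$ be the point of period $k$ with $x[0,k)=w0^{k-|w|}$, and suppose that $gx=\sigma^jx$. The point $gx$ is constant on $[|w|+\rho,k-\rho)$. This interval is longer than $w$, so the constant is $0$. Hence, modulo $k$, both ends of the copy of $w$ in $\sigma^jx$ lie in $[-\rho,|w|+\rho)$, and we may take $|j|\leq\rho$. Now $g$ and $\sigma^j$ have radius $\rho$ and agree on a point containing all words of length $2\rho+1$. Thus $g=\sigma^j$.
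\end{proof}

Next we introduce the automorphisms used throughout. The {\em markers} are the $175$ words $110^j10^{176-j}$, $1\leq j\leq175$, of common length $\ell=179$. Each marker ends with $0$, contains $01$, and contains $11$ only at its beginning. This gives two properties.
\begin{itemize}
\item[(M1)] Distinct occurrences of markers never overlap.
\item[(M2)] In a word $v1^\ell0^\ell w$, no occurrence of a marker meets the middle part $1^\ell0^\ell$.
\end{itemize}

Index the markers by $D_1\times D_2\times D_3$, where $D_1=D_3=\Z/5$ and $D_2=\Z/7$. A {\em site} of $x\in X$ is a position at which a marker begins. Each site thus carries three {\em labels}. By (M1), labels may be changed at will without changing the set of sites. For $r\in\{1,2,3\}$, let $\pi_r:X\to X$ replace all $r$-th labels by $0$. These maps are continuous and commute with $\sigma$ and with each other. Put
$$C_r=\{z\in\pi_rX\mid 0\text{ is a site of }z\},\qquad Q_r=\Alt(D_r).$$
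The space $C_r$ is compact and zero-dimensional, and the group $Q_r$ is simple and non-abelian.

For a clopen $U\subseteq C_r$ and $q\in Q_r$, let $\gamma_r(U,q)$ apply $q$ to the $r$-th label of $x$ at every site $i$ with $\sigma^i\pi_rx\in U$. This does not change $\pi_rx$, so $\gamma_r(U,q)\in G$. The map $\gamma_r(U,\cdot)$ is a homomorphism, injective if $U\neq\emptyset$. Moreover,
\begin{equation}\label{comm}
[\gamma_r(U,q),\gamma_r(V,q')]=\gamma_r(U\cap V,[q,q']),
\end{equation}
and $\gamma_r(U\cup V,q)=\gamma_r(U,q)\gamma_r(V,q)$ for disjoint $U,V$.

For a locally constant $e:C_r\to D_r$, let $T_r(e)$ add $e(\sigma^i\pi_rx)$ to the $r$-th label at every site $i$. Translations of $D_r$ are even permutations, so $T_r(e)$ is a product of elements $\gamma_r(U,q)$ with $e\neq0$ on $U$. We write $1_U$ for the indicator function of $U$, and set
$$\tau=T_1(1),\qquad g_0=T_2(1).$$
By (\ref{comm}), $T_r(1_U)$ is not central when $U\neq\emptyset$. In particular, $\tau$ is not central.

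\section{Normal subgroups and open sets}\label{normal}

In this section we determine the degrees of the symmetric quotients of $G$ that are relevant to the main theorem.

\subsection{Preliminary results}

For $z\in C_r$, let $Z(z)$ be the preimage under $\pi_r$ of the orbit closure of $z$, and let
$$U_R(z)=\{y\in C_r\mid y[-R,R]=z[-R,R]\}.$$
Our first lemma is a substitute for the fact that homeomorphisms with disjoint supports commute.

\begin{lem}\label{disj}
Let $z\in C_r$, $Z=Z(z)$, and let $g,h\in G$ satisfy $gZ\cap hZ=\emptyset$. Then, for all large $R$, the groups $g\gamma_r(U_R(z),Q_r)g^{-1}$ and $h\gamma_r(U_R(z),Q_r)h^{-1}$ commute elementwise.
\end{lem}

\begin{proof}
For a subshift $Y$, call $f\in G$ {\em $(Y,R,c)$-local} if $(fx)_0$ depends only on $x[-R-c,R+c]$, and $(fx)_0\neq x_0$ implies that both $x[-R+c,R-c]$ and $(fx)[-R+c,R-c]$ are words of $Y$. Each $\gamma_r(U_R(z),q)$ is $(Z,R,2\ell)$-local. If $f$ is $(Y,R,c)$-local and $g$ has radius $\rho$, then $gfg^{-1}$ is $(gY,R,c+2\rho)$-local. So it suffices to show, for disjoint subshifts $Y,Y'$, fixed $c$ and large $R$, that a $(Y,R,c)$-local $f$ commutes with a $(Y',R,c)$-local $f'$.

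By compactness, for some $b$ the subshifts $Y,Y'$ have no common word of length $b$. Let $R\geq3c+b$ and $J=[-R-c,R+c]$. Say that $x$ has {\em type $Y$} if $x[-R+c,R-c]$ is a word of $Y$, and similarly for $Y'$. For $j\in J$ the intervals of radius $R-c$ around $0$ and $j$ share at least $b$ positions. Hence, if $f'$ changes a letter of $x$ in $J$, then neither $x$ nor $f'x$ has type $Y$. The same holds with the roles exchanged.

Now compare $(ff'x)_0$ and $(f'fx)_0$. If neither map changes a letter of $x$ in $J$, both equal $x_0$. If only $f$ does, then $(ff'x)_0=(fx)_0$, and also $(f'fx)_0=(fx)_0$ because $fx$ does not have type $Y'$. The case where only $f'$ does is symmetric. If both do, then $x,f'x$ do not have type $Y$ and $x,fx$ do not have type $Y'$, so both letters again equal $x_0$.
\end{proof}

To a normal subgroup $K$ of $G$ we attach the open subset of $C_r$ which is the union of all clopen $U$ with $\gamma_r(U,Q_r)\subseteq K$. Its complement in $C_r$ is denoted by $F_r=F_r(K)$.

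\begin{lem}\label{open}
\begin{enumerate}
\item For $q\neq1$, we have $\gamma_r(U,q)\in K$ iff $U\cap F_r=\emptyset$. In particular, $T_r(e)\in K$ if $e$ vanishes on $F_r$.
\item If $h\in G$ preserves the sites and the $r$-th labels of every point and commutes with $\pi_r$, then $hF_r=F_r$. This applies to $h=T_{r'}(e\circ\pi_r)$ for $r'\neq r$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\gamma_r(U,q)\in K$, then $\gamma_r(U,Q_r)\subseteq K$ by simplicity, so $U$ misses $F_r$. By (\ref{comm}), the property $\gamma_r(V,Q_r)\subseteq K$ passes to clopen subsets of $V$. Hence, by compactness, a clopen set missing $F_r$ is a finite disjoint union of sets with this property. This proves (1). Item (2) follows from $h\gamma_r(U,q)h^{-1}=\gamma_r(hU,q)$.
\end{proof}

\subsection{Cofinite open sets}

We now show that the open sets attached to $K$ are cofinite, unless $K$ consists of powers of the shift.

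\begin{lem}\label{isol}
If $K\not\subseteq\langle\sigma\rangle$, there is $L$ such that every $z\in F_r$ has a non-zero site in $[-L,L]$.
\end{lem}

\begin{proof}
By Lemmas \ref{known}(1) and \ref{moves}, $\psi_k(K)$ contains $\Alt(O_k)$ for large $k$. So for some $k$ there is $g\in K$ that moves the orbit of the periodic point $p=\cdots0^{k-1}10^{k-1}1\cdots$. This point contains no marker.

For a marker $u$ with $r$-th label $0$, let $z_u\in C_r$ equal $u$ on $[0,\ell)$ and $p$ elsewhere. Its only site is $0$. Every point of $Z(z_u)$ is left asymptotic to a shift of $p$, and every point of $gZ(z_u)$ to a shift of $gp$. Thus these subshifts are disjoint. By Lemma \ref{disj} and since $g\in K$, the image of $\gamma_r(U_R(z_u),Q_r)$ in $G/K$ is abelian, hence trivial, for large $R$. Fix $R$ such that $U_R(z_u)\cap F_r=\emptyset$ for all $u$.

Put $b=R+3\ell$ and $L=2b+\ell$. Call a site {\em isolated} if there is no other site within distance $L$. Suppose that $0$ is an isolated site of some $z\in F_r$. Then $v=z[-b,0)$ and $v'=z[\ell,\ell+b)$ contain no marker. Let $v_0$ be the prefix of $v$ and $v_1$ the suffix of $v'$ of length $\ell$. By (M2), the words
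$$w=v_0\,1^\ell0^\ell\,p[-R,0),\qquad w'=p[\ell,\ell+R)\,1^\ell0^\ell\,v_1$$
of length $b$ contain no marker either.

Let $h$ exchange $vuv'$ and $wuw'$ wherever the middle word $u$ is a marker at an isolated site. The windows so modified are pairwise disjoint. An occurrence of a marker, in $x$ or in $hx$, that contains a changed letter would lie inside such a window, because the outer $\ell$ letters on each side are unchanged. By (M1) it would lie inside one of $v,v',w,w'$, which is impossible. So $h$ preserves sites and labels, satisfies $h^2=1$, and commutes with $\pi_r$. By Lemma \ref{open}(2), $hz\in F_r$. But $hz\in U_R(z_u)$ for $u=z[0,\ell)$, a contradiction.
\end{proof}

For $r'\neq r$, we may keep as markers only those whose $r'$-th label is $0$ and treat the others as ordinary text. The definitions of $\pi_r,C_r,\gamma_r,F_r$, and the proofs of Lemmas \ref{disj}, \ref{open}(1) and \ref{isol}, apply word for word to this smaller family.

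Call a periodic point $z\in C_1$ {\em regular} if $\pi_2z$ has the same period as $z$.

\begin{prop}\label{cof}
If $K\not\subseteq\langle\sigma\rangle$, then each $F_r$ is a finite set of periodic points. If also $\tau\notin K$, then $F_1$ contains a regular point.
\end{prop}

\begin{proof}
Let $r'\neq r$, and take $L$ from Lemma \ref{isol} for the smaller family just described. Let $V$ be the set of $z\in C_r$ whose $r'$-th label is zero at the site $0$ and non-zero at all other sites in $[-L,L]$. Then $\gamma_r(V,q)$ applies $q$ exactly at the isolated sites of the smaller family. So it lies in $K$, and $V\cap F_r=\emptyset$.

Let $z\in F_r$. Suppose that the points $\sigma^i\pi_{r'}z$, for the sites $i\in[-L,L]$, are pairwise distinct. Then a suitable $T_{r'}(e\circ\pi_r)$ gives any prescribed values to the $r'$-th labels at these sites, and so moves $z$ into $V$. This contradicts Lemma \ref{open}(2). Hence $\pi_{r'}z$ is periodic of period at most $2L$. This holds for both choices of $r'$, and $z$ is determined by the two projections. Thus the points of $F_r$ are periodic with bounded period, and $F_r$ is finite.

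If $\tau\notin K$, then $F_1\neq\emptyset$. Choose $z\in F_1$ for which the period $a$ of $\pi_2z$ is largest. Let $b$ and $c$ be the periods of $\pi_3z$ and $\pi_2\pi_3z$. Then $c$ divides $a$ and $b$, and $z$ has period $\lcm(a,b)$. Suppose $z$ is not regular. Then some prime power $y$ divides $b$ but not $a$. Put $d=\lcm(c,y)$, and let $z'$ be obtained from $z$ by adding $1$ to the third label at the sites in $d\Z$. Since $d$ divides $b$, this is the effect on $z$ of some $T_3(e\circ\pi_1)$, so $z'\in F_1$.

Let $a'$ be the period of $\pi_2z'$, a multiple of $c$. The sites where $\pi_2z$ and $\pi_2z'$ have different labels form the set $d\Z$, so $d$ divides $\lcm(a,a')$. Therefore $y$ divides $a'$, and so does $d$. It follows that $\sigma^{a'}$ fixes $\pi_2z$. Thus $a'$ is a multiple of $a$ different from $a$, contrary to the choice of $z$.
\end{proof}

\subsection{Separation and symmetric quotients}

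Let $z$ be a regular point of period $k$ with $s$ sites per period, and let $Z=Z(z)$. A point $y\in Z$ is determined by its first labels and by the point $\pi_1y=\sigma^jz$. By regularity, $\pi_2y$ determines both. So $\pi_2$ is injective on $Z$. As $g_0$ moves every point of $Z$ and $\pi_2g_0=\pi_2$, we get
\begin{equation}\label{g0}
g_0Z\cap Z=\emptyset.
\end{equation}
The period of a periodic point of $Z$ is a multiple of $k$. For such a multiple $p$, exactly $k\cdot5^{sp/k}$ points of $Z$ are fixed by $\sigma^p$.

The next lemma says that a finite set of periodic points is the only obstacle to separating $Z$ from $gZ$.

\begin{lem}\label{sep}
Let $P\geq1$ be such that $(7/5)^{sp/k}>k$ for all $p>P$. Let $g\in G$, and suppose $gZ\cap Z$ has no point of period at most $P$. Then there is a locally constant $e:C_2\to D_2$, vanishing at all points of period at most $P$, such that $T_2(e)Z\cap gZ=\emptyset$.
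\end{lem}

\begin{proof}
Let $Z^0$ be the set of points of $Z$ having a site at $0$. The map $\pi_2$ is injective on $Z$, so it preserves periods there and maps $Z^0$ homeomorphically onto a closed subset of $C_2$. Locally constant functions on closed subsets of $C_2$ extend to $C_2$, and $C_2$ has only finitely many points of period at most $P$. It is therefore enough to define $e$ on $Z^0$.

Let $b>P$ be a multiple of $k$. The number of words of length $b$ in $gZ$ is at most $c\cdot5^{sb/k}$, with $c$ independent of $b$. Each word of length $b$ in $Z$ contains at least $sb/k-1$ whole markers, and each of them admits seven second labels. So we can fix $b$ so large that every such word has a relabelling of its second labels which is not a word of $gZ$. Choose one for each word.

Take $B\subseteq Z$ from Lemma \ref{known}(2). Call $[i,i+b)$ a {\em block} of $y\in Z$ if $\sigma^iy\in B$. Distinct blocks are disjoint, and points of period less than $b$ have no blocks. If the marker at $0$ of $y\in Z^0$ lies inside a block, let $e(y)$ be the increment prescribed by the chosen relabelling of the word in that block. If the marker meets a block without lying inside it, let $e(y)=0$. This defines $e$ as a locally constant function on a clopen part of $Z^0$ that contains no point of period less than $b$.

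At points of period at most $P$, let $e=0$. On an orbit of length $p$ with $P<p<b$, there are $7^{sp/k}$ ways to choose the values of $e$. They send a given point of the orbit to distinct points fixed by $\sigma^p$. Only $k\cdot5^{sp/k}<7^{sp/k}$ such points lie in $gZ$, so we can choose values that send the orbit outside $gZ$. Finally, extend $e$ to a locally constant function on $Z^0$.

Let $y\in Z$. If $y$ has a block, then $T_2(e)y$ contains a word which is not a word of $gZ$. Otherwise $y$ has a period $p<b$. If $p>P$, then $T_2(e)y\notin gZ$ by construction. If $p\leq P$, then $T_2(e)y=y\notin gZ$ by hypothesis.
\end{proof}

\begin{thm}\label{quot}
Let $G_n$ act on a set $\Omega$ with at least five elements, so that every transposition of $\Omega$ is induced by an element of $G_n$. Suppose that the kernel $K$ of the action is not contained in $\langle\sigma\rangle$, and that $\tau\notin K$. Then $\Omega$ is finite and $|\Omega|=N_j(n)$ for some $j$.
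\end{thm}

\begin{proof}
Bars denote images in $G/K\leq\Sym(\Omega)$. By Proposition \ref{cof}, choose a regular $z\in F_1$, and put $Z=Z(z)$ and $\alpha_R=T_1(1_{U_R(z)})$. Since $F_1$ is finite, Lemma \ref{open}(1) shows that $\bar\alpha_R$ is, for all large $R$, one and the same element $\bar\alpha\neq1$. Put $\bar\beta=\bar g_0\bar\alpha\bar g_0^{-1}$.

Choose $P$ satisfying the inequality of Lemma \ref{sep} and bounding the periods of all points of $F_2$. Let $K_P=\bigcap_{j\leq P}\ker\psi_j$. For $h\in K_P$, the subshifts $hg_0Z$ and $g_0Z$ have the same points of period at most $P$. By (\ref{g0}), Lemma \ref{sep} applies to $g=hg_0$. The resulting $e$ vanishes on $F_2$, so $T_2(e)\in K$. By Lemma \ref{disj}, $T_2(e)\alpha_RT_2(e)^{-1}$ commutes with $g\alpha_Rg^{-1}$ for large $R$. Hence
\begin{equation}\label{central}
\bar\alpha\text{ commutes with }\bar h\bar\beta\bar h^{-1}\quad\text{for all }h\in K_P.
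\end{equation}

The group $A$ of even finitary permutations of $\Omega$ lies in $G/K$. It is simple, it is normal in $\Sym(\Omega)$, and its centralizer there is trivial. So every non-trivial subgroup of $\Sym(\Omega)$ normalized by $A$ contains $A$. If $\bar K_P\neq1$, this applies first to $\bar K_P$ and then to the group generated by the $\bar K_P$-conjugates of $\bar\beta$. By (\ref{central}), $\bar\alpha$ then centralizes $A$, a contradiction.

Thus $K_P\subseteq K$. Consequently $\Omega$ is finite and $\Alt(\Omega)$ is a composition factor of $G/K_P$. By Lemma \ref{known}(1), each quotient $K_{j-1}/K_j$, with $K_0=G$, is isomorphic to a normal subgroup of $\Sym(O_j)$. So every non-abelian composition factor of $G/K_P$ is one of the groups $\Alt(O_j)$, and $|\Omega|=|O_j|$ for some $j$.
\end{proof}

\section{The first order theories}\label{fo}

We now show that the quotients $\Sym(O_k)$ are visible in the first order language of groups, and use their degrees to recover $n$.

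\subsection{Defining the actions on periodic orbits}

To write Lemma \ref{sep} as a formula, we need a quantifier that reaches arbitrarily small neighborhoods of a periodic point without changing the action on $O_k$. The next lemma provides it.

\begin{lem}\label{width}
Let $r\in\{1,2\}$ and $k\geq\ell$. There is a non-central $t_r\in G$, fixing all points of period at most $k$, with the following property. If a locally constant $e:C_r\to D_r$ vanishes at all points of period at most $k$, then $T_r(e)$ is the product of a conjugate of $t_r$ and a conjugate of $t_r^{-1}$.
\end{lem}

\begin{proof}
Let $A$ be the finite set of points of $C_r$ of period at most $k$. Put
$$W=C_r\setminus\bigcup_{a\in A}U_{3k}(a),\qquad t_r=T_r(1_W).$$
Clearly $t_r$ fixes all points of period at most $k$.

We claim that every $z\in C_r\setminus A$ has a shift in $W$. Otherwise $z$ agrees, within distance $3k$ of each of its sites, with a point of period at most $k$. Let $a$ be this point for the site $0$, and let $p$ be its period. Then $\pm p$ are sites of $z$. The periodic points belonging to these two sites agree with $a$ on at least $2k$ consecutive positions, so they equal $a$. Continuing in both directions gives $z=a$, which proves the claim. In particular $W\neq\emptyset$, so $t_r$ is not central.

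Let $e$ vanish on $A$. By the claim and compactness, there is $b$ such that $e(z)\neq0$ implies $\sigma^jz\in W$ for some $|j|\leq b$. Since $|D_r|\geq3$, we can write $e=v-v'$ with locally constant $v,v'$ that vanish nowhere on $W$ and satisfy $v=e$, $v'=0$ outside $W$. It suffices to show that $T_r(v)$ is conjugate to $t_r$, as the same argument applies to $v'$.

For $x\in X$, put $z=\pi_rx$, let $(a_i)$ be the $r$-th labels of $x$, and write $v_i=v(\sigma^iz)$ for each site $i$. Define $\lambda x$ by changing these labels as follows:
\begin{itemize}
\item if $\sigma^iz\in W$, replace $a_i$ by $v_ia_i$;
\item if $\sigma^iz\notin W$ and $v_i\neq0$, replace $a_i$ by $a_i+v_ia_j$, where $j$ is the least element of $[i-b,i+b]$ with $\sigma^jz\in W$.
\end{itemize}
Since $D_r$ is a field, we can recover first the labels at the sites of the first kind and then the others. Thus $\lambda\in G$. For fixed $z$, the map $\lambda$ is linear in $(a_i)$ and sends the vector $(1_W(\sigma^iz))_i$ to $(v_i)_i$. Hence $\lambda t_r\lambda^{-1}=T_r(v)$.
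\end{proof}

\begin{thm}\label{def}
There is a formula of the language of groups which, for every $n\geq2$ and all large $k$, defines $\ker\psi_k$ in $G_n$ with suitable parameters. The same holds for the stabilizer of an element of $O_k$.
\end{thm}

\begin{proof}
Let $u$ be the marker with labels $(0,0,0)$ and let $s=\lfloor(k-1)/\ell\rfloor$. Let $z$ be the periodic point with repeating block $u^s0^{k-s\ell}$ starting at $0$. It is regular of period $k$ and has $s$ sites per period. For large $k$ we have $(7/5)^s>k$, so Lemma \ref{sep} applies to $Z=Z(z)$ with $P=k$.

Put $\alpha_R=T_1(1_{U_R(z)})$. Choose $R_0$ such that $z$ is the only point of period at most $k$ in $U_{R_0}(z)$, and put $\alpha=\alpha_{R_0}$. Let $A\subseteq O_k$ be the set of orbits contained in $Z$. Each of them has exactly one point $y$ with $\pi_1y=z$. It follows that $\psi_k(\alpha)$ permutes $A$ in cycles of length five and fixes all other orbits. By (\ref{g0}), the support $g_0A$ of $\beta=\psi_k(g_0\alpha g_0^{-1})$ is disjoint from $A$.

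Take $t_1,t_2$ from Lemma \ref{width}. Let $E_r$ be the set of products of a conjugate of $t_r$ and a conjugate of $t_r^{-1}$. This is a definable subset of $\ker\psi_k$. Consider the formula
$$\Sep(g):=\exists a\in E_1\;\exists b\in E_2\;\big([\,b(a\alpha)b^{-1},\,g(a\alpha)g^{-1}]=1\big).$$
It has two properties.
\begin{enumerate}
\item If $\Sep(g)$ holds, then $\psi_k(\alpha)$ commutes with $\psi_k(g\alpha g^{-1})$. This is clear.
\item If $gA\cap A=\emptyset$, then $\Sep(g)$ holds. Indeed, $gZ\cap Z$ then has no point of period at most $k$. Take $e$ from Lemma \ref{sep}, and then $R\geq R_0$ from Lemma \ref{disj}. By Lemma \ref{width}, $b=T_2(e)$ lies in $E_2$ and $a=\alpha_R\alpha^{-1}$ lies in $E_1$. These are the required witnesses.
\end{enumerate}

We claim that $h\in\ker\psi_k$ iff $\forall f\,\Sep(fhf^{-1}g_0)$. From left to right this follows from (2). Conversely, suppose $h$ moves some $x\in O_k$. Choose $y\in O_k$ with $y,hy\notin\{x,hx\}$, and fix $o\in g_0A$ and $o'\in A$. By Lemma \ref{known}(1), there is $f\in G$ sending $x,hx,y$ to $o,o',\beta o$ respectively, and sending $hy$ to $\beta^2o$ in case $hy\neq y$. Then $h'=\psi_k(fhf^{-1})$ satisfies $h'o=o'\in A$ and $h'\beta o\notin A$. So $h'\beta h'^{-1}$ does not preserve the support $A$ of $\psi_k(\alpha)$, and these two permutations do not commute. By (1), $\Sep(fhf^{-1}g_0)$ fails. This proves the claim.

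Finally, $G/\ker\psi_k=\Sym(O_k)$. In a symmetric group, a permutation $h$ fixes the point $1$ iff, for all $i,j\in\{2,3,4\}$, the transposition $h(1\,i)h^{-1}$ either equals $(1\,j)$ or does not commute with it. Three more parameters therefore define the stabilizer of an orbit.
\end{proof}

\subsection{Counting the orbits}

We regard a permutation group as a two-sorted structure, with points and permutations. The following lemma uses the counting method of \cite{gr51,ks17}, with cycles in the role of connected components. Such interpretations in symmetric groups are classical; see \cite{mc71}.

\begin{lem}\label{count}
Let $2\leq n<m$. There is a sentence $\theta$ which fails in the symmetric group of degree $N_j(m)$ whenever $N_j(m)\geq5$, and holds in the symmetric group of degree $N_k(n)$ for infinitely many $k$.
\end{lem}

\begin{proof}
Let $|\Omega|=N\geq5$ be finite. Every subset of $\Omega$ is the intersection of two supports, so in $\Sym(\Omega)$ we can quantify over subsets. Two sets have the same size iff a permutation maps one onto the other, and addition of sizes is given by disjoint union. The cycles of a permutation are its minimal non-empty invariant sets. For non-empty $A,B$, we have $|A|\cdot|B|=|C|$ iff there is a permutation such that $C$ is a union of its cycles, each of size $|A|$, and some subset of $C$ of size $|B|$ meets each of these cycles exactly once. Thus $\{0,\ldots,N\}$, with the graphs of $+$ and $\times$, is interpreted in $\Sym(\Omega)$ uniformly in $N$.

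Numbers below a fixed power of $N$ can be written as tuples of digits to base $\lfloor\sqrt N\rfloor$. So every property of $N$ defined by a bounded arithmetical formula is expressed by a sentence about $\Sym(\Omega)$. The relation $y=m^j$ is defined by a bounded formula \cite[Chapter V]{hp93}. Hence the same is true of the set $S$ of those $N$ for which
$$\big(1-\tfrac1{2m}\big)m^j\leq jN\leq m^j\quad\text{for some }j\geq1.$$
The set $S$ contains $N_j(m)$ for all large $j$; we add the finitely many remaining values to it. Let $\theta$ express $N\notin S$.

Let $N<N'$ be large elements of $S$, with witnesses $j,j'$. The sequence $m^j/j$ is non-decreasing. If $j'\leq j$, this gives $N'/N\leq4/3$. If $j'>j$, it gives
$$N'/N\geq\big(m-\tfrac12\big)\tfrac j{j+1}\geq m-\tfrac34.$$
But $N_{k+1}(n)/N_k(n)$ tends to $n$, and $2\leq n\leq m-1$. So, for large $k$, at least one of $N_k(n)$ and $N_{k+1}(n)$ lies outside $S$.
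\end{proof}

We can now prove our main theorem.

\begin{thm}\label{main}
For all $m,n\geq2$, the groups $G_m$ and $G_n$ are elementarily equivalent iff $m=n$.
\end{thm}

\begin{proof}
Let $n<m$. Let $\varphi(h,\bar c)$ be the formula of Theorem \ref{def} for the stabilizer of an orbit, and let $\theta$ be the sentence of Lemma \ref{count}. Consider the following assertion $\Phi$ about a group $\Gamma$. For every non-central $t\in\Gamma$ there are parameters $\bar c$ such that $\varphi(\cdot,\bar c)$ defines a subgroup $H$, and the action of $\Gamma$ on $\Omega=\Gamma/H$ has these properties:
\begin{enumerate}
\item $|\Omega|\geq5$, and every transposition of $\Omega$ is induced by an element of $\Gamma$;
\item some non-central element acts trivially, while $t$ acts non-trivially;
\item the permutation group induced on $\Omega$ satisfies $\theta$.
\end{enumerate}
The set $\Omega$, the action and its kernel are interpreted in $\Gamma$ with parameters $\bar c$. So $\Phi$ is a first order sentence of the language of groups.

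The sentence $\Phi$ is true in $G_n$. A non-central $t$ is not a power of $\sigma$. By Lemmas \ref{moves} and \ref{count} there are arbitrarily large $k$ such that $\psi_k(t)\neq1$ and $\Sym(O_k)$ satisfies $\theta$. For such a large $k$, Theorem \ref{def} gives parameters for which the action on $\Omega$ is the action on $O_k$. Property (1) holds by Lemma \ref{known}(1), and the element $t_1$ of Lemma \ref{width} is non-central and acts trivially.

The sentence $\Phi$ is false in $G_m$. Otherwise, apply it to the non-central element $t=\tau$ of $G_m$. By (1) and (2), the resulting action satisfies the hypotheses of Theorem \ref{quot}. So $|\Omega|=N_j(m)$ for some $j$, and the induced group is $\Sym(\Omega)$. This contradicts (3).
\end{proof}

\begin{cor}
Full shifts on alphabets of different sizes have non-isomorphic automorphism groups. In particular, $G_2\not\cong G_3$.
\end{cor}

\section{Conclusion}\label{con}

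Although the groups $G_n$ have the same subgroups up to isomorphism, their first order theories determine $n$. Several related questions remain open to us.

Our proofs are written for full shifts only. We expect them to extend to mixing shifts of finite type, where the argument would yield information about the zeta function. A stronger question is whether the automorphism group of such a shift, or even its theory, determines the shift up to conjugacy and time reversal. Counting periodic orbits cannot settle this.

Theorem \ref{quot} concerns quotients in which $\tau$ survives. We do not know whether this hypothesis can be dropped, and the methods of this paper say nothing about the quotient of $G_n$ by the normal closure of $\tau$.

Finally, $G_n$ is a computable group, so its theory is $m$-reducible to first order arithmetic. We have interpreted in $G_n$ arbitrarily long finite initial segments of arithmetic. It would be interesting to know whether the whole of $(\omega;+,\times)$ is interpretable in $G_n$, so that its theory has the same complexity as those of the lattices of effectively open sets in Euclidean spaces \cite{ks17}.

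\end{document}
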